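\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Image}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}
\newtheorem*{rem*}{Remark}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}

\begin{document}

\title[Images of multilinear polynomials of arbitrary degree]
{The images of multilinear polynomials of arbitrary degree evaluated on $n\times n$ matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The L'vov--Kaplansky conjecture says that the image of a multilinear
polynomial $p$ on $M_n(K)$ is a vector space. It is known in all
degrees for $n=2$ over quadratically closed fields, and over
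$\mathbb C$ when $n$ is very large compared with the degree. We obtain
a bound on $n$ in which the degree does not appear. Let $K$ be
algebraically closed, of any characteristic, and suppose that $p$ is
not an identity of $M_d(K)$. For $n\ge(2d+4)^5$ the image of $p$
contains $sl_n(K)$, and it is all of $M_n(K)$ if $p$ has a value of
nonzero trace on $M_d(K)$. For each such $p$, the conjecture holds for
all but at most $2(2d+4)^5$ values of $n$.
\end{abstract}

\maketitle

\section{Introduction}

Every square matrix of trace zero over a field is a commutator
\cite{AM}. A question of L'vov \cite[Question 1.98]{Dn}, also
attributed to Kaplansky, asks whether all multilinear polynomials
behave in this way. It is usually stated as follows.

\begin{conjecture}\label{LK}
The image $\Image p$ of a multilinear polynomial $p$ on $M_n(K)$ is
one of four spaces: $\{0\}$, the scalar matrices $K$, the trace zero
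matrices $sl_n(K)$, and $M_n(K)$.
\end{conjecture}

Work on the conjecture has gone in two directions; see the survey
\cite{Sur}. In the first, the degree of $p$ is arbitrary. Kanel-Belov,
Malev and Rowen \cite{BMR1} proved the conjecture for $n=2$ over
quadratically closed fields. Malev \cite{M} proved it for
$M_2(\mathbb R)$, and showed over any field that an image containing a
non-scalar $2\times2$ matrix contains $sl_2(K)$. For $n=3$ there is a
list of possible images \cite{BMR2}, and for larger $n$ there are lower
bounds on the dimension of the image \cite{BMR3}.

In the second direction the degree is bounded. Polynomials of degree
three were studied by Mesyan \cite{Mes} and by Dykema and Klep
\cite{DK}, and this case was completed by Vitas \cite{V1}. Recently
Vitas \cite{V2} proved the conjecture over $\mathbb C$ for polynomials
of any degree $m$, once $n$ exceeds a bound depending on $m$. His bound
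is larger than $2^{2^{m!}}$.

Here we keep the degree arbitrary, as in \cite{BMR1}, and still
determine the exact image on large matrices. The size required depends
only on the first matrix algebra on which $p$ does not vanish. Call $p$
{\it trace vanishing} on $M_n(K)$ if all its values there have trace
zero, and put
$$n_0=n_0(d)=(2d+4)^5 .$$

\begin{theorem}\label{main}
Let $K$ be an algebraically closed field, and let $p$ be a multilinear
polynomial, of any degree, which is not an identity of $M_d(K)$.
Evaluate $p$ on $M_n(K)$, where $n\ge n_0$.
\begin{enumerate}
\item $\Image p$ contains $sl_n(K)$.
\item If $p$ is not trace vanishing on $M_d(K)$, or more generally on
$M_{n-n_0+d}(K)$, then $\Image p=M_n(K)$.
\end{enumerate}
\end{theorem}

The hypothesis on the field is used only for the scalar matrices.

\begin{theorem}\label{inf}
Let $K$ be any infinite field, and let $p$ and $n$ be as in
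Theorem~\ref{main}. Then $\Image p$ contains all non-scalar matrices of
trace zero. Under the hypothesis of part {\rm(ii)} it contains all
non-scalar matrices.
\end{theorem}

Taking $d=2$ carries the classification of \cite{BMR1} over to all
$n\ge 8^5$, uniformly in $p$. If the image on $M_2(K)$ is nonzero, then
the image on $M_n(K)$ contains $sl_n(K)$. If the former is $M_2(K)$,
then the latter is $M_n(K)$. For general $d$ we have two consequences.

\begin{corollary}\label{few}
Let $K$ and $p$ be as in Theorem~\ref{main}. Then
Conjecture~\ref{LK} holds for $p$ for all but at most $2n_0$ values
of~$n$. If $p$ is trace vanishing on $M_n(K)$ and $n\ge n_0$, then $n$
is not one of the exceptions.
\end{corollary}

\begin{corollary}\label{deg}
Over an algebraically closed field of any characteristic,
Conjecture~\ref{LK} holds for polynomials of degree $m$ whenever
$n\ge(m+6)^5$.
\end{corollary}

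We do not prove the whole conjecture. For a given $p$, two intervals of
sizes remain open. One is $n<n_0$. The other consists of fewer than
$n_0$ sizes, beginning with the first size at which $p$ has a value of
nonzero trace. On the second interval we obtain only part (i) of
Theorem~\ref{main}. The exponent $5$ comes from the method, and we have
no reason to think that it is sharp.

We begin as in \cite[Proposition 2.1]{V2}: if all variables but one are
block diagonal and in general position, then the remaining variable
produces arbitrary off-diagonal blocks. The diagonal blocks are treated
in \cite{V2} through linear equations in roots of unity, and this is
where the degree enters. We use instead the hypersurface on which the
off-diagonal equations become singular. Multilinearity and a division
algebra argument in the manner of Amitsur show that the relevant
components of this hypersurface have multiplicity one. Taking residues
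along them, we prove that the trace is the only obstruction on the
diagonal blocks.

\section{Definitions and basic preliminaries}

Throughout, $K$ is an infinite field and $p$ is a multilinear
polynomial which is not an identity of $M_d(K)$. Degree one is trivial,
so we assume that the degree is $r+1\ge2$. Group the monomials of $p$
by their last letter. One of these groups is not an identity of
$M_d(K)$. Call its last letter $y$, and call the other variables
$x_1,\dots,x_r$. Then
$$p=\sum_\nu f_\nu\,y\,g_\nu ,$$
where $g_\nu$ is a word and $f_\nu$ is a scalar multiple of a word in
the $x_j$. Each $x_j$ occurs exactly once in $f_\nu g_\nu$. The sum $q$
of those $f_\nu$ for which $g_\nu=1$ is not an identity of $M_s(K)$ for
any $s\ge d$.

Fix an algebraically closed field $\Omega$ of infinite transcendence
degree over $K$. Unless stated otherwise, matrices have entries in
$\Omega$. A collection of matrices is {\it generic} over a subfield $F$
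if its entries are algebraically independent over $F$. If $F$ is not
mentioned, it is $K$. We use repeatedly that the dimension of the
solution space of a homogeneous linear system cannot decrease when its
parameters are specialized.

A {\it tuple of size $s$} is a sequence $S=(S^1,\dots,S^r)$ of
$s\times s$ matrices. For tuples $S,T$ of sizes $s,t$, define operators
on $s\times t$ matrices and on $t\times s$ matrices by
$$L_{S,T}(X)=\sum_\nu f_\nu(S)Xg_\nu(T),\qquad
L^*_{S,T}(Y)=\sum_\nu g_\nu(T)Yf_\nu(S).$$
They are adjoint with respect to the pairing $\tr(XY)$. Put
$$\Delta(S,T)=\det L_{S,T},\qquad C(S)=\ker L^*_{S,S}.$$
Note that $p$ is trace vanishing on $M_s(K)$ if and only if $I\in C(S)$
for a generic tuple $S$ of size $s$, and then this holds for every
tuple of size at most $s$.

We need a two-sided variant of Amitsur's theorem that generic matrices
generate a domain (see \cite{Row}).

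\begin{lemma}\label{Am}
Fix sizes $s,t$. Let $\varphi,\psi$ be operators of the form
$X\mapsto\sum a_i(S)Xb_i(T)$, where the $a_i,b_i$ are non-commutative
polynomials over $K$. Suppose that $\varphi$ is not zero for all
$(S,T)$. Then $\varphi$ is invertible for generic $(S,T)$, and for such
$(S,T)$ all eigenvalues of $\varphi^{-1}\psi$ have the same algebraic
multiplicity $\mu$. Thus $\mu$ divides $st$. At every pair $(S,T)$ at
which $\varphi$ is invertible, the multiplicities of the eigenvalues of
$\varphi^{-1}\psi$ are divisible by $\mu$.
\end{lemma}

\begin{proof}
Let $\sigma$ and $\tau$ act on $K(\xi_1,\dots,\xi_s,\eta_1,\dots,\eta_t)$
by permuting cyclically the $\xi_i$ and the $\eta_i$ respectively. The
skew polynomial ring in two commuting variables acting by $\sigma$ and
$\tau$ is a domain. Its ring of central fractions is a division algebra
$\mathcal D_1\otimes_F\mathcal D_2^{\rm op}$, where $F\supset K$ and
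$\mathcal D_1,\mathcal D_2$ are cyclic algebras of degrees $s,t$. After
splitting these algebras, $\mathcal D_1^r\times\mathcal D_2^r$ becomes a
Zariski dense set of pairs $(S,T)$.

At such pairs $\varphi$ and $\psi$ belong to
$\mathcal D_1\otimes_F\mathcal D_2^{\rm op}$. Hence $\varphi$ is
invertible when it is nonzero, and the characteristic polynomial of
$\varphi^{-1}\psi$ is a power of an irreducible polynomial over $F$.
All its roots therefore have the same multiplicity. The generic list of
multiplicities is attained on a nonempty open set, which meets our
dense set. This proves the assertions about generic pairs. The last
assertion holds because the $\mu$-th powers form a closed subset of the
monic polynomials of degree $st$.
\end{proof}

In particular, $q(S)$ is invertible for generic $S$ of size $s\ge d$.
Since
\begin{equation}\label{zero}
L_{S,0}(X)=q(S)X,
\end{equation}
the polynomial $\Delta$ is nonzero for all $s\ge d$ and all $t$.

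Let $D=(D^1,\dots,D^r)$ consist of $t\times s$ matrices. For a
polynomial $w$ in the $x_j$, let $w^D$ be the lower left block of its
value at the matrices
$\left(\begin{smallmatrix}S^j&0\\ D^j&T^j\end{smallmatrix}\right)$.
It depends linearly on $D$. For square matrices $B,B'$ of sizes $s,t$,
put
\begin{align*}
R_{S,T}(B,B',D)&=\sum_\nu\bigl(g_\nu^D\,B\,f_\nu(S)+g_\nu(T)\,B'\,f_\nu^D\bigr),\\
P_{S,T}(B,B',D)&=\adj(L^*_{S,T})\bigl(R_{S,T}(B,B',D)\bigr),
\end{align*}
where $\adj$ is the adjugate. These $t\times s$ matrices are polynomial
in all their arguments, linear in $D$, and linear in the pair $(B,B')$.

\begin{rem}\label{blocks}
Let $S=\bigoplus S_a$ and $T=\bigoplus T_b$. Then $L_{S,T}$ and
$L^*_{S,T}$ act on each block separately. For block diagonal $B,B'$,
the $(b,a)$ block of $R_{S,T}(B,B',D)$ is
$R_{S_a,T_b}(B_a,B'_b,D_{ba})$. If $\Delta(S_a,S_{a'})\ne0$ for all
$a\ne a'$, then $C(S)=\bigoplus C(S_a)$. By adding zero blocks, we also
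see that if one of the operators in Lemma~\ref{Am}, or $R_{S,T}(I,I,D)$,
vanishes identically for some sizes, then it does so for all smaller
sizes.
\end{rem}

\begin{lemma}\label{inner}
Let $B\in C(S)$ and $B'\in C(T)$. If $G$ is a $t\times s$ matrix and
$D^j=T^jG-GS^j$ for all $j$, then
$$P_{S,T}(B,B',D)=\Delta(S,T)\,(GB-B'G).$$
\end{lemma}

\begin{proof}
Induction on the length of a word gives $w^D=w(T)G-Gw(S)$. Therefore
$$R_{S,T}(B,B',D)=L^*_{S,T}(GB-B'G)-G\,L^*_{S,S}(B)+L^*_{T,T}(B')\,G,$$
and the last two terms are zero.
\end{proof}

\section{Images of polynomials}

From now on $N=2d+3$, so that $n_0=(N+1)^5$.

\begin{rem*}
Here is the plan. We take the $x_j$ lower block triangular, and use $y$
to produce a prescribed nonzero upper right block. Prescribing the rest
of the value is then a linear problem. Its obstructions are the
solutions of the system \eqref{system} below. That system makes sense
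even when some of the operators $L_{S,T}$ are singular, so we may bound
its solution space at a very degenerate choice of the parameters.

The commutator $p=xy-yx$ is a useful example. Here $\Delta(S,T)$ is the
resultant of two characteristic polynomials, and $C(S)$ is the
centralizer of $S$. When $S$ and $T$ share a single simple eigenvalue,
the equations $P_{S,T}(B,0,D)=0$ say that $B$ kills the corresponding
eigenvector of $S$. Enough such equations force $B=0$.
Lemma~\ref{residue} extends this to every $p$.
\end{rem*}

\subsection{The hypersurface $\Delta=0$}

\begin{definition}
A pair $(S,T)$ is {\it simple} if, for some $j$, replacing $T^j$ by
$zT^j$ turns $\Delta(S,T)$ into a polynomial in $z$ with a simple root
at $z=1$.
\end{definition}

The simple pairs form an open subset of the hypersurface $\Delta=0$. At
a simple pair, $\Delta$ has nonzero differential with respect to $T$.
It also has nonzero differential with respect to $S$, since it is
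homogeneous in $(S^j,T^j)$. Consequently $L^*_{S,T}$ has corank one. If
$Y_{S,T}$ spans its kernel, then
\begin{equation}\label{line}
P_{S,T}(B,B',D)\ \text{is always a scalar multiple of}\ Y_{S,T}.
\end{equation}
We take $Y_{S,T}$ with entries in the field $K(S,T)$.

For a tuple $S$ of size at most $N$, let $S^+$ be the tuple $S\oplus0$
of size $N$.

\begin{lemma}\label{simple}
Let $s\in\{N-2,N\}$ and $t=N$. Let $h$ be an irreducible factor of
$\Delta$ over $\bar K$ such that $h(S,S^+)=0$ for all $S$. Then $h$
involves the entries of $S$, and the generic points of the hypersurface
$h=0$ are simple pairs.
\end{lemma}

\begin{proof}
By \eqref{zero}, $h(S,0)\ne0$ whenever $q(S)$ is invertible. Since
$h(0,0)=0$, the first assertion follows.

Write $s=2e+1$, so that $e\ge d$. Choose $S=S'\oplus S''$, with
summands of sizes $e$ and $e+1$, such that $q(S)$ is invertible. Let
$T(z)$ be obtained from $S^+$ by multiplying its $j$-th member by an
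indeterminate $z_j$, for each $j$. The polynomial $h(S,T(z))$ is
nonzero at $(0,\dots,0)$ and zero at $(1,\dots,1)$. So it involves some
$z_j$, and so does its nonzero multiple $\Delta(S,T(z))$. Fix this $j$.

Write $L=\varphi+\psi$, where $\varphi$ comes from the monomials in
which $x_j$ precedes $y$, and $\psi$ from those in which $x_j$ follows
$y$. By multilinearity, $\varphi$ is linear in $S^j$ and does not
involve $T^j$, while $\psi$ is linear in $T^j$ and does not involve
$S^j$. By the choice of $j$, the operator $\psi$ is nonzero on some
block of the pair $(S,T(z))$. It vanishes on the blocks belonging to
the zero summand of $T(z)$. Hence, by Remark~\ref{blocks}, $\psi$ does
not vanish identically for the sizes $(e+1,e+1)$. Also $\varphi$ is
given by \eqref{zero} at $T=0$. Let $\mu$ be the multiplicity given by
Lemma~\ref{Am} for the sizes $(s,N)$.

We claim that $\mu=1$. Take $S=S'\oplus S''$ and
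$T=(T'\oplus T'')^+$, where $(S',S'',T',T'')$ is generic of sizes
$e,e+1,e,e+1$. Then $\varphi$ is invertible and $\varphi^{-1}\psi$ acts
blockwise. By Lemma~\ref{Am} it is invertible on the block $(S'',T'')$.
Multiply the $j$-th member of $T''$ by $z$ and that of $S''$ by
$w^{-1}$. This multiplies $\varphi^{-1}\psi$ by $zw$ on the block
$(S'',T'')$, and by $1$, $z$ or $w$ on each other block. For suitable
$z,w$, no eigenvalue of the block $(S'',T'')$ occurs in another block.
Hence $\mu$ divides $(e+1)^2$. It also divides $sN$. Both $s$ and $N$
belong to $\{2e+1,2e+3\}$, so they are prime to $e+1$. This proves the
claim.

Thus, for generic $(S,T)$, the polynomial $\det(\varphi+z\psi)$ has only
simple roots. It is obtained from $\Delta$ by replacing $T^j$ with
$zT^j$. The same replacement in $h$ gives a nonconstant polynomial in
$z$ with nonzero constant term. Any root of the latter gives a simple
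pair on $h=0$. Since simplicity is an open condition, the lemma
follows.
\end{proof}

\begin{lemma}\label{residue}
$ $
\begin{enumerate}
\item Let $S$ be generic of size $N-2$ or $N$. There are at most $N^2$
tuples $T_i$ of size $N$, each of them generic when taken alone, such
that the pairs $(S,T_i)$ are simple and the equations
$$B\in C(S),\qquad P_{S,T_i}(B,0,D)=0\quad\text{for all } i,D$$
imply $B=0$.
\item Let $T$ be generic of size $cN$, where $c\ge1$, and let $F$ be
the algebraic closure of $K(T)$. There are finitely many tuples $S_i$
of size $N$ over $F$ such that the pairs $(S_i,T)$ are simple and the
equations
$$B'\in C(T),\qquad P_{S_i,T}(0,B',D)=0\quad\text{for all } i,D$$
imply $B'=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Z$ be a component of the hypersurface $\Delta(S,\cdot)=0$
passing through $S^+$, and let $T$ be a generic point of $Z$ over
$\overline{K(S)}$. Counting transcendence degrees, we see that $(S,T)$
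is a generic point of $h=0$ for an irreducible factor $h$ of $\Delta$
over $\bar K$. The polynomial $h(S,\cdot)$ vanishes on $Z$, hence at
$S^+$. As $S$ is generic, Lemma~\ref{simple} applies to $h$. So $(S,T)$
is simple, and $T$ is generic because $h$ involves $S$. In particular,
$Z$ has multiplicity one in $\Delta(S,\cdot)$.

Suppose that $B\in C(S)$ satisfies $P_{S,T}(B,0,D)=0$ for all such
$Z$ and $T$, and all $D$. These points $T$ are dense in each $Z$, so
$P_{S,T}(B,0,D)$, as a polynomial in $T$, vanishes on each $Z$. By unique
factorization, the rational function
$$Y(T,D)=P_{S,T}(B,0,D)/\Delta(S,T)$$
is regular near $T=S^+$. It is linear in $D$. Lemma~\ref{inner} gives
$$Y\bigl(T,(T^jG-GS^j)_j\bigr)=GB.$$
Put $T=S^+$, and let $G$ be the matrix of the inclusion of $\Omega^s$
in $\Omega^N$, where $s$ is the size of $S$. Then the left side is
zero, so $B=0$. Since $\dim C(S)\le N^2$, at most $N^2$ of the tuples
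$T$ already force $B=0$.

(ii) For $c=1$, exchange the roles of the two tuples. By
Lemma~\ref{simple}, each component of $\Delta(\cdot,T)=0$ through the
point $S=T$ has multiplicity one, and its $F$-points giving simple
pairs are dense in it. If $P_{S,T}(0,B',D)$ vanishes at all these
points, then $P_{S,T}(0,B',D)/\Delta(S,T)$ is regular near $S=T$.
Lemma~\ref{inner} with $G=I$, evaluated at $S=T$, gives $B'=0$. Again
finitely many points suffice.

For general $c$, let $T_0=T_1\oplus\dots\oplus T_c$, where
$(T_1,\dots,T_c)$ is generic with members of size $N$. Collect the
tuples $S_1,\dots,S_l$ supplied by the case $c=1$ for all the $T_b$.
Suppose that $S_i$ was chosen for $T_b$. Then $\Delta(S_i,\cdot)$ is a
nonzero polynomial over $\overline{K(T_b)}$, so
$\Delta(S_i,T_{b'})\ne0$ for $b'\ne b$. Hence $(S_i,T_0)$ is simple. By
Remark~\ref{blocks}, the equations in (ii) for $T_0$ imply $B'=0$.

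Now consider the $\bar K$-variety of all $(T,S_1,\dots,S_l)$ with
$\Delta(S_i,T)=0$ for each $i$. The points at which all the pairs are
simple and the equations imply $B'=0$ form an open subset. We have
just seen that it is nonempty. Its projection to the space of tuples
$T$ is smooth, since the $i$-th equation has nonzero differential with
respect to $S_i$. So the projection is dominant, and its fiber over a
generic $T$ has an $F$-point.
\end{proof}

\subsection{A linear system with only scalar solutions}

Put $k=N^2+2$.

\begin{lemma}\label{row}
Let $T$ be a tuple of size $cN$, let $v$ be a row vector of length
$cN$, and let $S_1,\dots,S_k$ be tuples of size $N$. Assume that
$(T,v,S_1,\dots,S_k)$ is generic. Suppose that $\lambda I\in C(S_1)$,
$B'\in C(T)$, and
$$v\,P_{S_i,T}(\lambda I,B',D)=0\quad\text{for all } i,D.$$
Then $B'=\lambda I$.
\end{lemma}

\begin{proof}
Let $W$ be the space of pairs $(\lambda,B')$ such that $B'\in C(T)$ and
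$\lambda I\in C(S)$ for every $S$ of size $N$. For such an $S$, let
$W(S)\subseteq W$ be defined by $vP_{S,T}(\lambda I,B',D)=0$ for all
$D$. Put
$$W_0=W,\qquad W_i=W(S_1)\cap\dots\cap W(S_i),\qquad
W_\infty=\bigcap_S W(S).$$
The pair in the statement lies in $W_k$.

First let $(\lambda,B')\in W_\infty$. Let $F=\overline{K(T)}$, and let
$S$ run over the tuples supplied by Lemma~\ref{residue}(ii). Since $v$
is generic over $F$, we have $vY_{S,T}\ne0$. By \eqref{line},
$P_{S,T}(\lambda I,B',D)=0$ for these $S$ and all $D$. This is a linear
system over $F$, and by Lemma~\ref{residue}(ii) its solutions in $W$
are determined by $\lambda$. So $B'=0$ if $\lambda=0$, and otherwise
$\lambda^{-1}B'$ has entries in $F$. On the other hand,
Lemma~\ref{inner}, applied to any $S$ with $\Delta(S,T)\ne0$, gives
$vB'=\lambda v$. As $v$ is generic over $F$, we obtain $B'=\lambda I$.

It remains to prove that $W_k=W_\infty$. The space $W_{i-1}$ is defined
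over a field over which $S_i$ is generic. Therefore
\begin{equation}\label{stop}
W_i=W_{i-1}\quad\text{implies}\quad W_{i-1}=W_\infty .
\end{equation}
If $c=1$, then $\dim W\le N^2+1=k-1$, and \eqref{stop} gives
$W_{k-1}=W_\infty$.

For general $c$, specialize $T$ to a direct sum of $c$ tuples of size
$N$, keeping all the remaining entries generic. By Remark~\ref{blocks}
and the case $c=1$, the equations defining $W_{k-1}$ then force every
block of $B'$ to equal the corresponding block of $\lambda I$. Hence
$\dim W_{k-1}\le1$ for the original $T$ as well. So $W_k$ is either zero
or equal to $W_{k-1}$. In both cases $W_k=W_\infty$.
\end{proof}

A {\it configuration} consists of finitely many tuples $S_a$, each with
a column vector $u_a$, and finitely many tuples $T_b$, each with a row
vector $v_b$. The length of each vector is the size of its tuple. To a
configuration we attach a linear system in square matrices $B_a,B'_b$:
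\begin{equation}\label{system}
\begin{gathered}
B_a\in C(S_a),\qquad B'_b\in C(T_b),\\
v_b\,P_{S_a,T_b}(B_a,B'_b,D)\,u_a=0\quad\text{for all } a,b,D.
\end{gathered}
\end{equation}
Its coefficients are polynomials over $K$ in the entries of the
configuration.

\begin{lemma}\label{config}
Let $n\ge n_0$. There is a configuration with the following properties.
\begin{enumerate}
\item The sizes of its tuples add up to $n$. Each $S_a$ has size $N-2$
or $N$. One of the $T_b$ has size $t\ge n-n_0+N$, and the others have
size $N$.
\item Every solution of \eqref{system} has the form $B_a=\lambda I$,
$B'_b=\lambda I$, with the same $\lambda$ throughout.
\item If there is a nonzero solution, then $p$ is trace vanishing on
$M_t(K)$, and $R_{S,T}(I,I,D)$ vanishes identically for the sizes
$(N,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We form families numbered $0,1,\dots,k+1$. For the family $\gamma$,
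choose a generic tuple $\Sigma_\gamma$, of size $N-2$ if $\gamma=0$ and
of size $N$ otherwise. Attach to it the tuples supplied by
Lemma~\ref{residue}(i). Make the choices for the different families in
subfields of $\Omega$ which are algebraically independent over $K$.

The tuples $S_a$ are $N$ copies of each $\Sigma_\gamma$ with
$\gamma\ge1$, together with $l$ copies of $\Sigma_0$. Here $l$ is
determined by $N\le l<2N$ and $l(N-2)\equiv n\pmod N$, which is
possible because $N$ is odd. The tuples $T_b$ are all the attached
tuples and one further tuple $T_\infty$. The sizes other than that of
$T_\infty$ add up to at most
$$(N^2+3)N^2+2N^2+(N^2+4)N^3\le n_0-N .$$
Choose the size $t$ of $T_\infty$ so that the total is $n$. Then $N$
divides $t$, and (i) holds. Finally, take $T_\infty$ and all the vectors
$u_a,v_b$ to be jointly generic over the previous choices.

Consider a solution of \eqref{system}. Let $S_a$ and $S_{a'}$ be copies
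of $\Sigma_\gamma$, and let $T_b$ be attached to $\Sigma_\gamma$. The
vectors are generic over $K(\Sigma_\gamma,T_b)$, so \eqref{line} gives
$$P_{\Sigma_\gamma,T_b}(B_a,B'_b,D)=0=P_{\Sigma_\gamma,T_b}(B_{a'},B'_b,D).$$
Subtracting eliminates $B'_b$, and Lemma~\ref{residue}(i) gives
$B_a=B_{a'}$. Thus $B_a$ depends only on the family.

Next, $\Delta(S_a,T_\infty)\ne0$. By Lemma~\ref{inner},
$v_\infty(GB_a-B'_\infty G)u_a=0$ for all $G$, that is,
$$(B_au_a)\,v_\infty=u_a\,(v_\infty B'_\infty).$$
So there is a scalar $\lambda$ such that
$v_\infty B'_\infty=\lambda v_\infty$ and $B_au_a=\lambda u_a$ for all
$a$. The vectors $u_a$ of one family span the whole column space. Hence
$B_a=\lambda I$ for all $a$.

Now fix $b$. The pair $(T_b,v_b)$ is generic, and at least $k$ of the
tuples $\Sigma_1,\dots,\Sigma_{k+1}$ are jointly generic over it. For
each of them we have $v_bP_{\Sigma_\gamma,T_b}(\lambda I,B'_b,D)=0$,
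again because the $u_a$ span. Lemma~\ref{row} gives $B'_b=\lambda I$,
which proves (ii).

Suppose that $\lambda\ne0$. Then $I\in C(T_\infty)$, so $p$ is trace
vanishing on $M_t(K)$. Also $v_\infty P_{\Sigma_1,T_\infty}(I,I,D)=0$
for all $D$. Since $v_\infty$ is generic over $K(\Sigma_1,T_\infty)$
and $\Delta(\Sigma_1,T_\infty)\ne0$, we obtain
$R_{\Sigma_1,T_\infty}(I,I,D)=0$ for all $D$ over $K$, hence for all
$D$. The pair $(\Sigma_1,T_\infty)$ is generic, so (iii) follows.
\end{proof}

\subsection{Non-scalar matrices}

\begin{proof}[Proof of Theorem~\ref{inf}]
Let $\varepsilon\in\{0,1\}$ be the dimension of the solution space in
Lemma~\ref{config}. Under the hypothesis of Theorem~\ref{main}(ii) we
have $\varepsilon=0$, because $t\ge n-n_0+d$.

Choose a configuration over $K$, with the same sizes, such that the
solution space of \eqref{system} has dimension at most $\varepsilon$,
all the vectors are nonzero, and $\Delta$ is nonzero on every ordered
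pair of tuples occupying different places in the configuration. These
are finitely many nonempty open conditions, so they can be met over the
infinite field $K$. For the rest of the proof all matrices are over
$K$.

Put $S=\bigoplus S_a$ and $T=\bigoplus T_b$. Join the $u_a$ into a
column $u$ and the $v_b$ into a row $v$. The operators $L_{S,T}$ and
$L_{T,S}$ are invertible. Evaluate $p$ at
$$x_j=\begin{pmatrix}S^j&0\\ D^j&T^j\end{pmatrix},\qquad
y=\begin{pmatrix}Y_1&X\\ Z&Y_2\end{pmatrix},\qquad
\text{where } X=L_{S,T}^{-1}(E).$$
The upper right block of the value is $E$. The pair of its diagonal
blocks is
$$\Lambda_E(Y_1,Y_2,D)=\Bigl(L_{S,S}(Y_1)+\sum_\nu f_\nu(S)Xg_\nu^D,\ \
L_{T,T}(Y_2)+\sum_\nu f_\nu^DXg_\nu(T)\Bigr).$$
The lower left block is $L_{T,S}(Z)$ plus terms not involving $Z$, so
it can be made arbitrary without changing the other blocks.

For fixed $E$ the map $\Lambda_E$ is linear. A pair $(B,B')$
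annihilates its image under the trace pairing if and only if
$$B\in C(S),\qquad B'\in C(T),\qquad
\tr\bigl(X\,R_{S,T}(B,B',D)\bigr)=0\ \text{ for all } D.$$
By Remark~\ref{blocks}, the first two conditions say that $B$ and $B'$
are block diagonal, with $B_a\in C(S_a)$ and $B'_b\in C(T_b)$. Taking
$D$ supported on one block and using adjointness, we rewrite the third
as
$$\tr\bigl(E_{ab}\,P_{S_a,T_b}(B_a,B'_b,D)\bigr)=0\quad\text{for all } a,b,D.$$
For $E=uv$ these conditions are exactly \eqref{system}. Hence $uv$
belongs to the open set $\mathcal U$ of matrices $E$ for which the image
of $\Lambda_E$ has codimension at most $\varepsilon$.

If $\varepsilon=1$, then $(I,I)$ annihilates the image of every
$\Lambda_E$, by Lemma~\ref{config}(iii) and Remark~\ref{blocks}. We
conclude that $\Image p$ contains every matrix of trace zero whose upper
right block lies in $\mathcal U$. If $\varepsilon=0$, the same holds
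with no condition on the trace.

Now let $A$ be non-scalar, and choose a vector $w$ with $Aw\notin Kw$.
Choose a subspace containing $w$ but not $Aw$, of dimension equal to
the size of $T$. In a basis ending with a basis of this subspace, the
upper right block $E_0$ of $A$ is nonzero. The rank one matrix $uv$ can
be written as $G_1E_0G_2$ with square matrices $G_1,G_2$. Therefore
$G_1E_0G_2\in\mathcal U$ is a nonempty open condition on $(G_1,G_2)$,
and it holds for some invertible $G_1,G_2$ over $K$. Conjugation by
$G_1\oplus G_2^{-1}$ moves the upper right block of $A$ into
$\mathcal U$. Since $\Image p$ is invariant under conjugation, the
theorem is proved.
\end{proof}

\subsection{Scalar matrices}

The last lemma uses the grading by clock and shift matrices, as in
\cite{DK}, in a form suited to every characteristic.

\begin{lemma}\label{scalar}
Let $K$ be algebraically closed. If $I$ lies in the linear span of the
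image of $p$ on $M_n(K)$, then $\Image p$ contains all scalar matrices.
\end{lemma}

\begin{proof}
Grade $M_n(K)$ by $\Z/n\Z$, giving the matrix unit $e_{ij}$ degree
$j-i$. The automorphism $\sigma(e_{ij})=e_{i+1,j+1}$ preserves this
grading. Its semisimple and unipotent parts $\sigma_s,\sigma_u$ are
powers of $\sigma$. The eigenspaces of $\sigma_s$ refine the grading to
an algebra grading by $\Z/n\Z\times K^\times$, with $\sigma_u$-stable
components.

By hypothesis, $p$ is nonzero on a product $H_1\times\dots\times H_{r+1}$
of components whose total degree is trivial. Its values there are
diagonal and fixed by $\sigma_s$. Replace the $H_i$ by
$\sigma_u$-stable subspaces of least total dimension on which $p$ is
still nonzero. The subspace $(\sigma_u-1)H_i$ is stable and proper, so
$p$ vanishes when its $i$-th argument lies in it. Thus applying
$\sigma_u$ to the arguments, one at a time, does not change the value of
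$p$. So $p$ has a nonzero diagonal value fixed by both $\sigma_s$ and
$\sigma_u$, hence by $\sigma$. Such a matrix is scalar, and its
multiples are values as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The spaces $sl_n(K)$ and $M_n(K)$ are spanned by their non-scalar
elements. Theorem~\ref{inf} supplies these elements, and
Lemma~\ref{scalar} supplies any nonzero scalar ones.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{few}]
Let $n\ge n_0$. If $p$ is trace vanishing on $M_n(K)$, then
$\Image p=sl_n(K)$ by Theorem~\ref{main}(i). Otherwise $n\ge d'$, where
$d'$ is the least size at which $p$ is not trace vanishing.
Theorem~\ref{main}(ii) then applies unless $n<d'+n_0-d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{deg}]
Let $p\ne0$ have degree $m$, and take $d=\lfloor m/2\rfloor+1$, so that
$n_0\le(m+6)^5$. The algebra $M_d(K)$ has no nonzero identity of degree
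less than $2d$ (see \cite{Row}), so $p$ is not an identity of it. We
have $\tr p=\tr(p'y)$, where $p'=\sum_\nu g_\nu f_\nu$. If $p'=0$, then
$p$ is trace vanishing in every size, and its image is $sl_n(K)$ by
Theorem~\ref{main}(i). If $p'\ne0$, then $p'$ is not an identity of
$M_d(K)$, and the image is $M_n(K)$ by Theorem~\ref{main}(ii).
\end{proof}

\end{document}
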